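\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\sZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\mincut}{Mincut}
\DeclareMathOperator{\cyl}{cyl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\spa}{span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\title{Fluctuations of the maximal flow and roughness of minimal cutsets in first passage percolation on $\sZ^d$}
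\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract:} We study maximal flows on $\sZ^d$, $d\geq 2$, for i.i.d.\ capacities bounded away from $0$ and infinity, with no assumption on the strength of the disorder. We prove that, in a direction of curvature of the flow constant, a minimal cutset of size $n$ has typical height at most $n^{3/(d+2)+o(1)}$. If the atom at the smallest capacity is not too large, the variance of the flow lies between $n^{d-1-3/(d+2)-o(1)}$ and $Cn^{d-1}$. Directions of curvature exist in every two-dimensional plane, and the bounds on the variance hold in particular for the flow from a large Wulff crystal to infinity. For $d=2$ these are the exponents of Newman and Piza. In high dimension, they determine the roughness and fluctuation exponents up to $O(1/d)$.

\section{Introduction}
Maximal flows entered first passage percolation with the work of Grimmett and Kesten \cite{GK} in the plane and of Kesten \cite{Kesten} in dimension $3$. Each edge of $\sZ^d$ receives a random capacity. The largest flow that the network can carry between two sets is the smallest capacity of a set of edges that separates them. In the plane, such a cutset is a path in the dual lattice. For $d\geq 3$ it is a hypersurface, which is also the zero temperature domain wall of an Ising ferromagnet with random couplings.

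The first order behavior is well understood. The flow per unit area in a direction $v$ converges to the flow constant $\nu(v)$ \cite{Kesten,RT}, and $\nu$ governs the flow through a general domain \cite{CT}. For a compact convex set $A$, Garet \cite{Garet} for $d=2$ and Dembin \cite{Dembin} for $d\geq3$ showed that the minimal capacity $\mincut(nA,\infty)$ of a cutset between $nA$ and infinity is equivalent to $n^{d-1}\int_{\partial A}\nu(n_A)\,d\cH^{d-1}$, where $n_A$ is the exterior normal.

The next questions are the order $n^\zeta$ of the height of a minimal cutset of size $n$, and the order $n^{2\chi}$ of the variance of its capacity. For $d=2$, Newman and Piza \cite{NP} proved $\zeta\leq 3/4$ and $2\chi\geq 1/4$ in directions of curvature. For $d\geq3$, one has $2\chi\leq d-1$ by standard concentration. Dembin and Garban \cite{DG} gained a logarithm in this bound for the flow from the top to the bottom of a cylinder. They also gave the lower bound $cn^{d-1}/h$ on the variance in a cylinder of height $h$, which is $n^{d-2}$ for a cube, and they asked whether the variance of an anchored cutset is of order $n^{d-1}$ in high dimension. Bassan, Gilboa and Peled \cite{BGP} proved localization in the axis direction for $d\geq4$, provided the distribution of the capacities is concentrated enough. Dembin, Elboim, Hadas and Peled \cite{DEHP} obtained $\zeta\leq\max(0,(5-d)/4)$ at any disorder for a harmonic model of surfaces, by means of a shear symmetry that the lattice model does not have. To our knowledge, no analogue of the theorem of Newman and Piza has been published for cutsets in $\sZ^d$, $d\geq 3$. We prove one here.

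We assume throughout that the distribution $G$ of the capacities is supported in $[a,b]$, where $a>0$ is the minimum of the support and $b<\infty$. We extend $\nu$ to a norm on $\sR^d$, and $\cW_\nu$ denotes its Wulff crystal.

\begin{defn}\label{defcurv}
Let $q\geq1$ and $\kappa>0$. A unit vector $v$ is $(q,\kappa)$-curved if there is a unit vector $u$ orthogonal to $v$ such that
$$\forall s\in\,]0,1]\qquad \nu(v+su)+\nu(v-su)-2\nu(v)\geq \kappa s^q\,.$$
It is a direction of curvature if it is $(2,\kappa)$-curved for some $\kappa>0$.
\end{defn}

Curvature is required along a single tangent vector, and no unproved hypothesis is needed to find such directions.

\begin{prop}\label{abundance}
Every two-dimensional subspace of $\sR^d$ contains a direction of curvature. The exterior normal to $\cW_\nu$ is a direction of curvature at $\cH^{d-1}$-almost every point of $\partial\cW_\nu$.
\end{prop}

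Given a unit vector $v$, let $H=\{x\in\sZ^d:x\cdot v\leq0\}$. For a finite set $\Omega\subset\sZ^d$, we consider the sets $S$ that agree with $H$ outside $\Omega$, and we minimize the capacity of the boundary edges of $S$ that have an endpoint in $\Omega$. The minimum is denoted by $\tau(\Omega)$, and an optimal $S$ is called a minimizer in $\Omega$. For a hyperrectangle $P\subset v^\perp$, we set $\cyl(P,h)=(P+[-h,h]v)\cap\sZ^d$. Then $\tau(\cyl(P,h))$ is the maximal flow between the two halves of the boundary of the cylinder. Our main result is the following.

\begin{thm}[Variance of the maximal flow]\label{thmvar}
Let $d\geq2$ and assume that $G(\{a\})<1-p_c(d)$. Let $X_n$ be one of the following flows.
\begin{enumerate}[(i)]
\item $X_n=\mincut(nA,\infty)$, where $A$ is a compact convex set with non-empty interior and $n_A$ is a direction of curvature on a subset of $\partial A$ of positive $\cH^{d-1}$ measure. One may take $A=\cW_\nu$.
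\item $X_n=\tau(\cyl(nP,h_n))$, where $v$ is a direction of curvature, $P\subset v^\perp$ is a non-degenerate hyperrectangle and $h_n\geq1$.
\end{enumerate}
There is a constant $C$ such that, for every $\eta>0$ and all $n$ large enough,
$$n^{\,d-1-\frac{3}{d+2}-\eta}\leq \Var(X_n)\leq Cn^{d-1}\,.$$
\end{thm}

As in \cite{WA,NP}, the lower bound follows once we know that the cutset stays in a thin deterministic region. This is the content of the next theorem.

\begin{thm}[Height of minimal cutsets]\label{thmheight}
Let $d\geq2$, let $v$ be $(q,\kappa)$-curved and let $0<\beta<(d-1)/(2q-1)$. There is a constant $C$, depending only on $d,a,b,q,\kappa,\beta$, such that the following holds for all $n\geq1$. If $\Omega$ is finite and lies within distance $n$ of the line $\sR v$, then for every $x\in\sZ^d$ with $x\cdot v\neq0$,
$$\Prb\big[\,x\in S\Delta H\text{ for some minimizer $S$ in }\Omega\,\big]\leq \frac{Cn}{|x\cdot v|^{1+\beta}}\,.$$
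In particular, the expected volume of $S\Delta H$ is at most $Cn^{d-1+1/(1+\beta)}$.
\end{thm}

Thus $\zeta\leq 3/(d+2)$ in a direction of curvature, and $\zeta\leq1/d$ wherever $\nu$ is not differentiable. For $d=3$ we get $\zeta\leq3/5$ and a variance at least $n^{7/5-o(1)}$. As $d$ goes to infinity, $\zeta$ tends to $0$ and $\chi=(d-1)/2-O(1/d)$, uniformly in $G$. On the way, we estimate the cost of confining a cutset to a slab. Let $Q_L\subset v^\perp$ be the hypersquare of side $L$ centered at $0$, and let
$$\delta(h)=\limsup_{L\to\infty}\frac{\E\,\tau(\cyl(Q_L,h))}{L^{d-1}}-\nu(v)\,.$$

\begin{thm}[Flow through a slab]\label{thmslab}
Let $v$ and $\beta$ be as in Theorem \ref{thmheight}. Then $\delta(h)\leq h^{-q\beta}$ for all $h$ larger than a constant depending only on $d,a,b,q,\kappa,\beta$.
\end{thm}

Let us describe the proof. A geodesic can be cut at a point for free, and its pieces can then be compared with the time constant. Cutting a surface into pieces of size $n$ costs at least $1/n$ per unit area. This exceeds the elastic energy $(n^{\zeta}/n)^2$ as soon as $\zeta<1/2$. We therefore measure the elastic energy with streams instead. Curvature provides two stationary streams that are almost maximal in the direction $v$ and have different horizontal means. Both almost saturate any cheap cutset, so the flow lines of their difference seldom cross it. Suppose that the cutset is confined to a \emph{deterministic} region, which we call a tube. By stationarity, a flow line visits all positions relative to the tube at the same rate. Hence a tube that contains a cheap cutset is almost invariant along some long path: a slope $\theta$ costs $\theta^q$ per unit area.

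It remains to replace the random cutset by a deterministic tube. We show that a cutset of slope $\theta$ can be described at resolution $w$ with an entropy of about $\theta w^{1-d}$ per unit area. By concentration, the freedom to choose this description gains at most $(\theta w^{1-d})^{1/2}$. A flatter cutset has less entropy, hence is flatter still, and the iteration leads to $\theta\approx w^{-(d-1)/(2q-1)}$. For $q=2$, the relation $w=\theta n$ gives the exponent $3/(d+2)$.

Several ingredients come from earlier work. Stationary streams are the counterpart of the stationary Busemann functions of \cite{DH}, and of the calibrations used in periodic media in \cite{CGN}. Balancing the entropy of a coarse description against concentration goes back to \cite{FFS,Kesten}. The averaging argument of section \ref{sslab} is inspired by the construction of plane-like minimizers in \cite{CdlL,ChT}. The density estimates of section \ref{stools} are classical, see \cite{DS,CdlL}, and \cite{DG} for the lattice.

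Our exponents are not expected to be sharp. The predictions are $\zeta\approx0.41$ for $d=3$, $\zeta\approx0.22$ for $d=4$ and $\zeta=0$ for $d\geq5$, see \cite{HH,DEHP}. As in \cite{NP}, we do not prove that a prescribed direction, such as an axis, is a direction of curvature.

The paper is organized as follows. Sections \ref{smodel} to \ref{sback} contain the definitions, the tools and the proof of Proposition \ref{abundance}. In section \ref{sflat} we show that cheap tubes are flat, and in section \ref{scoarse} we carry out the iteration. Theorems \ref{thmslab}, \ref{thmheight} and \ref{thmvar} are proved in sections \ref{sslab}, \ref{sheight} and \ref{svar}.

\section{The model}\label{smodel}
\subsection{The environment}
The capacities $t(e)$ of the nearest neighbor edges of $\sZ^d$ are independent with law $G$. The capacity of a set of edges $E$ is $V(E)=\sum_{e\in E}t(e)$. We write $p_c(d)$ for the critical parameter of bond percolation and $\be_1,\dots,\be_d$ for the canonical basis.

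\subsection{Cutsets}
For $S\subset\sZ^d$, let $\partial S$ be the set of edges with exactly one endpoint in $S$, and let $E(S)$ be the set of edges with at least one endpoint in $S$. Thus
\begin{align*}
\tau(\Omega)&=\min\big\{\,V(\partial S\cap E(\Omega)):\ S\Delta H\subset\Omega\,\big\}\,,\\
\mincut(A,\infty)&=\inf\big\{\,V(\partial S):\ S\text{ finite},\ A\cap\sZ^d\subset S\,\big\}\,.
\end{align*}
When $S\Delta S'$ is finite, the difference $V(\partial S')-V(\partial S)$ is defined by keeping only the edges of $E(S\Delta S')$. An edge by edge inspection shows that, if $S\setminus S'$ is finite,
\begin{equation}\label{submod}
V(\partial(S\cup S'))-V(\partial S')\leq V(\partial S)-V(\partial(S\cap S'))\,.
\end{equation}
In particular, the union of two minimizers in $\Omega$ is a minimizer, and there is a largest minimizer.

\subsection{Streams}
A stream is a function $f$ on ordered pairs of neighbors such that $f(x,y)=-f(y,x)$. It is admissible if $|f(x,y)|\leq t(\langle x,y\rangle)$ for every edge. It satisfies the node law at $x$ if $\sum_yf(x,y)=0$. A \emph{stationary stream} is an admissible stream that satisfies the node law everywhere and is a translation covariant measurable function of the capacities. Its mean is the vector $\sum_k\E[f(0,\be_k)]\,\be_k$.

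\section{Some notations and useful results}\label{stools}
\subsection{Geometric notations}
We set $D=d-1$. We fix a unit vector $v$ and an orthonormal basis of $v^\perp$, which identifies $v^\perp$ with $\sR^D$ and $Q_L$ with $[-L/2,L/2]^D$. The height of $x$ is $z(x)=x\cdot v$, and $\pi x$ is its orthogonal projection on $v^\perp$. We define
$$H_s=\{x\in\sZ^d:z(x)\leq s\},\qquad \cC_L=\{x\in\sZ^d:\pi x\in Q_L\},\qquad\Lambda(L,h)=\cyl(Q_L,h)\,,$$
and $\partial_LS=\partial S\cap E(\cC_L)$. If $\Lambda(L,1)\subset\Omega\subset\cC_L$ and $S\Delta H\subset\Omega$, then $\partial S\cap E(\Omega)=\partial_LS$. We write $B(x,r)=\{y\in\sZ^d:\|y-x\|_\infty\leq r\}$.

Until section \ref{svar}, the positive constants $c,C,C_1,\dots$ depend only on $d,a,b,q,\kappa,\beta$, and not on $v$. The same is true of the thresholds in the expressions ``$h$ large'', ``$w$ large'' and ``$n$ large''. The parameter $L$ always goes to infinity first: the terms $O(L^{D-1})$ and the expression ``$L$ large'' may depend on all the other parameters.

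The number of points of $\cC_L$ with height in an interval of length $l$ is at most $C(l+1)L^D$ for $L\geq1$. It is at least $clL^D$ if $l,L\geq2\sqrt d$. The number of edges of $\partial_LH$ parallel to $\be_k$ differs from $|v\cdot\be_k|L^D$ by at most $CL^{D-1}$. For a stream $f$, let
$$\flux_L(f,S)=\sum_{\langle x,y\rangle\in\partial_LS,\ x\in S}f(x,y)\,.$$
Let $f$ be a stationary stream with mean $\xi$, and suppose that $S\Delta H$ is a finite subset of $\cC_L$. The node law and the count above give
\begin{equation}\label{flux}
\flux_L(f,S)=\flux_L(f,H),\qquad\big|\E\flux_L(f,H)-(\xi\cdot v)L^D\big|\leq C\|\xi\|_2L^{D-1}\,.
\end{equation}

\subsection{Concentration}
We use the following form of Talagrand's inequality \cite{Talagrand}. If $F$ is a concave function of independent variables with values in $[a,b]$, and is $\lambda$-Lipschitz for the Euclidean norm, then $\Prb[|F-\E F|\geq x]\leq C\exp(-cx^2/\lambda^2)$. In particular, if $F$ is the minimum of $V(E)$ over a finite deterministic family of sets $E$ with at most $N$ edges each, then
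\begin{equation}\label{conc}
\forall x\geq0\qquad\Prb\big[\,|F-\E F|\geq x\,\big]\leq C\exp(-cx^2/N)\,.
\end{equation}

\subsection{Regularity of minimizers}
The results of this subsection hold for all capacities in $[a,b]$.

\begin{lem}\label{density}
Let $x\in S$ and $r\geq1$. If the capacity of $\partial S$ cannot be decreased by removing from $S$ a subset of $B(x,r)$, then $|S\cap B(x,r)|\geq cr^d$.
\end{lem}
\begin{proof}
Let $S_k=S\cap B(x,k)$ and $m_k=|S_k|$. At most $m_{k+1}-m_k$ edges join $S_k$ to $S\setminus S_k$, and the other edges of $\partial S_k$ belong to $\partial S$. For $k\leq r$, comparing $S$ with $S\setminus S_k$ gives $a|\partial S_k\cap\partial S|\leq b(m_{k+1}-m_k)$. By the isoperimetric inequality,
$$m_k^{1-1/d}\leq|\partial S_k|\leq(1+b/a)(m_{k+1}-m_k)\,.$$
Hence $m_{k+1}^{1/d}\geq m_k^{1/d}+c$, and $m_0=1$.
\end{proof}

A set $\Omega$ with $\Lambda(L,1)\subset\Omega\subset\Lambda(L,h)$ is called \emph{$(L,h)$-regular} if the following holds for each of the two sets $H\setminus\Omega$ and $H^c\setminus\Omega$. Every point of the set is a corner of a cube of side $h$, with any orientation, whose lattice points all belong to the set. For instance, $\Lambda(L,h)$ is $(L,h)$-regular. Given $S$, we define
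$$I_r=\{x:B(x,r)\subset S\},\qquad O_r=\{x:B(x,r)\cap S=\emptyset\}\,.$$

\begin{lem}\label{regularity}
There is an integer $K=K(d,a,b)\geq4$ such that the following holds. Let $S$ be a minimizer in an $(L,h)$-regular set $\Omega$ and let $1\leq r\leq h$.
\begin{enumerate}[(i)]
\item For $L\geq h$, we have $|\Lambda(L,h)\setminus(I_r\cup O_r)|\leq CrL^D$.
\item If $Kr\leq h$, then $B(x,Kr)$ meets $I_{2r}$ for every $x\in S$, and meets $O_{2r}$ for every $x\notin S$.
\end{enumerate}
\end{lem}
\begin{proof}
We first claim that $|S\cap B(x,r)|\geq cr^d$ for all $x\in S$. We may assume $r\geq2$. If $B(x,r/2)$ meets $H\setminus\Omega$, this follows from the regularity of $\Omega$. Otherwise it follows from Lemma \ref{density}. The same holds for $S^c$.

If $y\notin I_r\cup O_r$, both $S$ and $S^c$ therefore have at least $cr^d$ points in $B(y,2r)$. By the isoperimetric inequality in a cube \cite{BL}, this cube contains at least $cr^D$ edges of $\partial S$. Each edge lies in at most $Cr^d$ such cubes. Hence, for every finite set $U$,
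\begin{equation}\label{layer}
|U\setminus(I_r\cup O_r)|\leq Cr\,\big|\{e\in\partial S:\ e\subset U+B(0,2r)\}\big|\,.
\end{equation}
Comparing $S$ with $H$ gives $|\partial_LS|\leq CL^D$, and (i) follows.

For (ii), let $x\in S$. Replacing $S$ by $H$ inside $B(x,2Kr)$ shows that $\partial S$ has at most $C(Kr)^D$ edges in this cube. By \eqref{layer}, at most $CK^Dr^d$ points of $B(x,Kr)$ lie outside $I_{2r}\cup O_{2r}$. On the other hand, $B(x,Kr)$ contains at least $cK^dr^d$ points of $S$. For $K$ large, one of them belongs to $I_{2r}$. The case $x\notin S$ is identical.
\end{proof}

\section{Background on the flow constant}\label{sback}
In Theorem \ref{LLN} and Proposition \ref{streams}, $G$ is any distribution with bounded support in $[0,+\infty[$.

\begin{thm}[see \cite{RT}]\label{LLN}
For every unit vector $v$ and every function $h(L)$ going to infinity, $\E\,\tau(\Lambda(L,h(L)))/L^D$ converges to $\nu(v)$. The homogeneous extension of $\nu$ is convex and even. It is a norm if and only if $G(\{0\})<1-p_c(d)$.
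\end{thm}

In \cite{RT} the boundary condition is placed on the inner boundary of the cylinder. This amounts to changing its dimensions by a bounded quantity and the flow by $O(L^{D-1})$. A diagonal argument shows that the non-increasing function $\delta$ tends to $0$ at infinity. The Wulff crystal is
$$\cW_\nu=\{\xi\in\sR^d:\ \xi\cdot y\leq\nu(y)\text{ for all }y\}\,,$$
and $\nu(y)=\max\{\xi\cdot y:\xi\in\cW_\nu\}$ by convexity. We shall also use the following fact \cite{McMullen}: if $A$ is a compact convex set with non-empty interior, then $\cH^{d-1}$-almost every point of $\partial A$ belongs to a closed Euclidean ball of positive radius contained in $A$.

\begin{proof}[Proof of Proposition \ref{abundance}]
Let $v$ minimize $\nu$ on the unit circle of the subspace, and let $u$ be a unit vector of the subspace orthogonal to $v$. Then $\nu(v\pm su)\geq\nu(v)\sqrt{1+s^2}$, which proves the first claim. Suppose now that $\xi\in\partial\cW_\nu$ belongs to a ball of radius $\rho$ contained in $\cW_\nu$, and let $v$ be the normal at $\xi$. Then $\nu(y)\geq(\xi-\rho v)\cdot y+\rho\|y\|_2$ for all $y$, with equality at $y=v$. The second difference in Definition \ref{defcurv} is thus at least $2\rho(\sqrt{1+s^2}-1)$.
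\end{proof}

\begin{prop}\label{streams}
Every $\xi\in\cW_\nu$ is the mean of a stationary stream.
\end{prop}
\begin{proof}
Consider a translation invariant law of a pair $(t,f)$, where $t$ is i.i.d.\ with law $G$ and $f$ is admissible and satisfies the node law. Then $\E[f\,|\,t]$ is a stationary stream with the same mean. These laws form a compact convex set, so the set $\mathcal K$ of the means of stationary streams is compact and convex. By separation, it suffices to find for each unit vector $v$ a point $\xi\in\mathcal K$ with $\xi\cdot v\geq\nu(v)$.

Let $h=\sqrt L$ and $\Lambda=\Lambda(L,h)$. The max-flow min-cut theorem gives an admissible stream $f_L$ supported on $E(\Lambda)$, which satisfies the node law in $\Lambda$ and has flux $\tau(\Lambda)$ out of every set $S$ with $S\Delta H\subset\Lambda$. For $|s|\leq h-1$, take $S=(H_s\cap\Lambda)\cup(H\setminus\Lambda)$. This shows that the flux of $f_L$ out of $H_s$ is $\tau(\Lambda)$ up to an error $ChL^{D-1}$, due to the lateral edges. This flux is at most $CL^D$ in absolute value for all $s$, and vanishes for $|s|>h+1$. Integrating over $s$, we obtain
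$$\Big|\sum_{x\in\sZ^d}\sum_{k=1}^df_L(x,x+\be_k)\,(v\cdot\be_k)-2h\,\tau(\Lambda)\Big|\leq CL^D\,.$$
Now translate $(t,f_L)$ so that a uniform point of $\Lambda$ becomes the origin, and take a subsequential limit in law. Since $|\Lambda|\sim2hL^D$ and $|\partial\Lambda|=o(|\Lambda|)$, the limit is a law of the type above. By Theorem \ref{LLN}, its mean satisfies $\xi\cdot v=\nu(v)$.
\end{proof}

\section{Cheap tubes are flat}\label{sflat}
From now on and until section \ref{svar}, $v$ is $(q,\kappa)$-curved. We fix a constant $M$ such that $(b/a)|\partial_LH|\leq ML^D$ for all $L\geq1$.

A set $S$ is \emph{compatible} with a pair $(I,O)$ if $I\subset S$ and $S\cap O=\emptyset$. A \emph{tube} in $\Lambda=\Lambda(L,h)$ is a pair $(I,O)$ with $H\setminus\Lambda\subset I$ and $H^c\setminus\Lambda\subset O$ that admits a compatible set $S$ with $|\partial_LS|\leq ML^D$. Its volume is $|(I\cup O)^c|$. We define
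$$F(I,O)=\min\{V(\partial_LS):\ S\text{ compatible with }(I,O)\},\qquad\overline F(I,O)=\E F(I,O)\,.$$
Thus $\overline F$ is a deterministic function of the tube. The optimal sets satisfy $|\partial_LS|\leq(b/a)ML^D$, so \eqref{conc} applies to $F(I,O)$ with $N=CL^D$.

Let $I$ and $O$ be disjoint and let $\gamma$ be a nearest neighbor path. We list the successive visits of $\gamma$ to $I\cup O$. We denote by $\alt(\gamma;I,O)$ the number of pairs of consecutive visits of which one is in $I$ and the other in $O$. This number is non-decreasing in $I$ and $O$, and superadditive under concatenation. The path crosses the boundary of any compatible set at least $\alt(\gamma;I,O)$ times. For a path $\gamma$ from $0$ to a point $y$, we set
$$\spa(\gamma)=\|\pi y\|_2,\qquad N(\gamma;I,O)=\sum_{x\in\cC_L}\alt(x+\gamma;I,O)\,.$$

\begin{defn}
Let $T=\lceil h^{dq+1}\rceil$. The pair $(I,O)$ is $\theta$-flat if there is a path $\gamma$ starting at $0$, with at most $T$ steps, such that
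$$\spa(\gamma)\geq h^d\qquad\text{and}\qquad N(\gamma;I,O)\leq\theta\,\spa(\gamma)\,L^D\,.$$
\end{defn}

\begin{prop}\label{flat}
Let $h$ be large and $h^{-qD}\leq\ep\leq\kappa/3$. For $L$ large, every tube in $\Lambda(L,h)$ with $\overline F(I,O)\leq(\nu(v)+\ep)L^D$ is $2(3\ep/\kappa)^{1/q}$-flat.
\end{prop}
\begin{proof}
Let $s=(3\ep/\kappa)^{1/q}$ and let $u$ be as in Definition \ref{defcurv}. Choose $\xi^\pm\in\cW_\nu$ such that $\xi^\pm\cdot(v\pm su)=\nu(v\pm su)$, and set
$$R=(\xi^+-\xi^-)\cdot u,\qquad\Delta=2\nu(v)-(\xi^++\xi^-)\cdot v\geq0\,.$$
Then
\begin{equation}\label{sR}
sR=\nu(v+su)+\nu(v-su)-2\nu(v)+\Delta\geq3\ep+\Delta\,.
\end{equation}
In particular, $R\geq\kappa s^{q-1}\geq ch^{-D(q-1)}$. Let $f^\pm$ be stationary streams with means $\xi^\pm$, and let $g=f^+-f^-$.

We first show that $g$ is small on a cheap cutset. Let $S$ be optimal for $F(I,O)$. On each edge of $\partial S$, oriented out of $S$, we have $|g|\leq(t-f^+)+(t-f^-)$. We sum over $\partial_LS$ and use \eqref{flux}. Outside $E(\cC_L)$, the set $\partial S$ coincides with $\partial H$. For $L$ large, uniformly in the tube, we get
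\begin{equation}\label{leak}
\E\sum_{e\in\partial_{L+2T}S}|g(e)|\leq(2\ep+\Delta)L^D+O(L^{D-1})\leq sRL^D\,.
\end{equation}

Next, we decompose $g$ into paths. Let $g_+=\max(g,0)$. By the node law,
$$m(x):=\sum_yg_+(x,y)=\sum_yg_+(y,x)\leq2db\,.$$
For a path $\gamma=(\gamma_0,\dots,\gamma_T)$ starting at $0$ and for $x\in\sZ^d$, we write $x_i=x+\gamma_i$ and
$$W_x(\gamma)=g_+(x_0,x_1)\prod_{i=1}^{T-1}\frac{g_+(x_i,x_{i+1})}{m(x_i)}\,,$$
with $0/0=0$. Fix $i<T$ and two neighbors $y,y'$. Summing over the steps after time $i+1$, and then over the steps before time $i$, we obtain
\begin{equation}\label{marginal}
\sum_{x,\gamma}W_x(\gamma)\,\mathbf 1\{x_i=y,\ x_{i+1}=y'\}=g_+(y,y')\,.
\end{equation}
By stationarity, $\mu(\gamma)=\E W_x(\gamma)$ does not depend on $x$, and $\sum_\gamma\mu(\gamma)=\E\, m(0)\leq2db$. Taking $y=0$ in \eqref{marginal} gives
$$\sum_\gamma\mu(\gamma)(\gamma_{i+1}-\gamma_i)=\sum_{y'}\E[g_+(0,y')]\,y'=\xi^+-\xi^-\,.$$
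Hence $\sum_\gamma\mu(\gamma)\,\gamma_T\cdot u=TR$. As $\gamma_T\cdot u\leq\spa(\gamma)$, we have for $h$ large
\begin{equation}\label{progress}
\sum_{\gamma:\ \spa(\gamma)\geq h^d}\mu(\gamma)\spa(\gamma)\geq TR-2db\,h^d\geq\frac{TR}2\,.
\end{equation}
On the other hand, for $x\in\cC_L$, the path $x+\gamma$ crosses $\partial_{L+2T}S$ at least $\alt(x+\gamma;I,O)$ times. By \eqref{marginal},
$$\sum_{x\in\cC_L}\sum_\gamma W_x(\gamma)\alt(x+\gamma;I,O)\leq T\sum_{e\in\partial_{L+2T}S}|g(e)|\,.$$
Since the tube is deterministic, taking expectations and using \eqref{leak} yields
$$\sum_\gamma\mu(\gamma)N(\gamma;I,O)\leq sTRL^D\,.$$
Comparing with \eqref{progress}, we find a path with $\spa(\gamma)\geq h^d$ and $N(\gamma;I,O)\leq2s\spa(\gamma)L^D$.
\end{proof}

\section{Coarse description of a minimizer}\label{scoarse}
\subsection{Flat minimizers have little entropy}

\begin{lem}\label{entropy}
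Let $h$ be large, let $h^{-D}\leq\theta\leq h$, and let $r\geq1$ be an integer with $d(K+2)r\leq h$. For $L$ large, there is a deterministic family $\cF(r,\theta)$ of tubes in $\Lambda(L,h)$ such that
$$\log|\cF(r,\theta)|\leq C\theta r^{-D}(\log h)^2L^D$$
and the following holds. If $S$ is a minimizer in an $(L,h)$-regular set and $(I_r,O_r)$ is $\theta$-flat, then $S$ is compatible with a tube $(I,O)\in\cF(r,\theta)$ that satisfies $I_{(K+2)r}\subset I$ and $O_{(K+2)r}\subset O$.
\end{lem}
\begin{proof}
Let $\gamma$ be a path given by the flatness of $(I_r,O_r)$. We write $\lambda=\spa(\gamma)$, $N=N(\gamma;I_r,O_r)$, $\Lambda=\Lambda(L,h)$ and $U=\Lambda+B(0,Kr)$. A \emph{piece} is a set $\{x+\gamma_i:i_1\leq i\leq i_2\}$ together with a label, \emph{in} or \emph{out}. We shall find a small collection of pieces such that
\begin{enumerate}[(a)]
\item the pieces labelled \emph{in} avoid $O_r$, and the pieces labelled \emph{out} avoid $I_r$;
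\item for every $y\in U$, some piece meets $B(y,r)$.
\end{enumerate}

Say that $x\in\cC_L$ is relevant if $x+\gamma$ meets $\{|z|\leq2h\}$. Note that $\{z<-2h\}\subset I_r$ and $\{z>2h\}\subset O_r$. So if $x$ is relevant and $\alt(x+\gamma;I_r,O_r)=0$, the minimal or the maximal height of $x+\gamma$ lies in $[-2h,2h]$. There are therefore at most $N+ChL^D$ relevant points.

We select each relevant point independently with probability
$$p=\frac{3d^{2}\log h}{r^D\lambda}\leq1\,.$$
For each selected $x$, we split $x+\gamma$ into $\alt(x+\gamma;I_r,O_r)+1$ time intervals, each of which avoids $I_r$ or $O_r$, and we label them according to (a). Then, for each $y\in U$ at which (b) fails, we add the one-point piece $\{y\}$, labelled \emph{in} if and only if $y\in S$. Both (a) and (b) now hold.

Some coordinate takes at least $\lambda/d$ values along $\gamma$. Hence there are at least $r^D\lambda/d$ points $x$ such that $x+\gamma$ meets $B(y,r)$. They are all relevant, except for $O(L^{D-1})$ points $y\in U$ close to the lateral boundary. For the other points $y$, the probability that we add $\{y\}$ is at most $h^{-3d}$. Recall that $N\leq\theta\lambda L^D$, $h/\lambda\leq h^{-D}\leq\theta$ and $r\leq h$. The expected number of pieces is at most
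$$p(2N+ChL^D)+Ch^{1-3d}L^D+O(L^{D-1})\leq k:=\big\lceil C\theta r^{-D}(\log h)L^D\big\rceil\,.$$
So there is a collection of at most $k$ pieces satisfying (a) and (b).

To any collection of pieces, we associate the pair
\begin{align*}
I&=(H\setminus\Lambda)\cup\{x\in\Lambda:\ B(x,(K+1)r)\text{ meets no piece labelled \emph{out}}\}\,,\\
O&=(H^c\setminus\Lambda)\cup\{x\in\Lambda:\ B(x,(K+1)r)\text{ meets no piece labelled \emph{in}}\}\,.
\end{align*}
Consider the collection built above. Let $x\in\Lambda\setminus S$. By Lemma \ref{regularity}, there is $y\in B(x,Kr)$ with $B(y,r)\subset O_r$. By (b), some piece meets $B(y,r)$, and by (a) it is labelled \emph{out}. Hence $x\notin I$, which proves $I\subset S$. Conversely, if $x\in I_{(K+2)r}$, then $x\in S$ and $B(x,(K+1)r)\subset I_r$, so $x\in I$ by (a). In the same way, $O_{(K+2)r}\subset O\subset S^c$. Since $|\partial_LS|\leq ML^D$, the pair $(I,O)$ is a tube.

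We let $\cF(r,\theta)$ consist of all the tubes associated with a path of at most $T$ steps and a collection of at most $k$ of its pieces, with base points $x$ in $U\cup\Lambda(L,2h+T)$. The number of paths does not depend on $L$. For a given path, there are at most $k'=\lceil CT^3L^D\rceil$ possible pieces, hence at most $(\mathrm e k'/k)^k$ collections. As $k'/k\leq h^C$, the bound on $|\cF(r,\theta)|$ follows.
\end{proof}

\subsection{The iteration}

\begin{prop}\label{iteration}
Let $0<\beta<D/(2q-1)$. There is an integer $C_1$ such that the following holds for every large integer $w$ and every $h$ with $dC_1w\leq h\leq w^{4d}$. Let $\ep_0\geq0$ and let $\Omega_L$ be $(L,h)$-regular sets such that
$$\limsup_{L\to\infty}\frac{\E\,\tau(\Omega_L)}{L^D}\leq\nu(v)+\ep_0\,.$$
Assume that $\ep_0\leq w^{-q\beta}$ or that $2q\beta<D$. Then, with probability going to $1$ as $L\to\infty$, for every minimizer $S$ in $\Omega_L$ there is a tube $(I,O)$ in $\Lambda(L,h)$ with
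$$I_{C_1w}\subset I,\qquad O_{C_1w}\subset O,\qquad\overline F(I,O)\leq\big(\nu(v)+\ep_0+w^{-q\beta}\big)L^D\,.$$
\end{prop}
\begin{proof}
Since $(2q-1)\beta<D$, we can choose an integer $J$ such that the numbers $\beta_j=j\beta/J$ satisfy
\begin{equation}\label{exponents}
2q\beta_{j+1}<\beta_j+D\qquad\text{for }0\leq j<J\,.
\end{equation}
If $2q\beta<D$, we take $J=1$. We set $C_1=(K+2)^J$, $r_j=(K+2)^jw$ and $\theta_j=C_2w^{-\beta_j}$, where $C_2\geq1$ is a large constant. For $j<J$, Lemma \ref{entropy} gives
$$\log|\cF(r_j,\theta_j)|\leq Cw^{-\beta_j-D}(\log w)^2L^D\,.$$
By \eqref{exponents}, for $w$ large this is much smaller than $w^{-2q\beta_{j+1}}L^D$. By \eqref{conc} and a union bound, the following inequalities hold together with probability going to $1$:
\begin{align}
&\overline F(I,O)\leq F(I,O)+\tfrac12w^{-q\beta_{j+1}}L^D\quad\text{for all $j<J$ and }(I,O)\in\cF(r_j,\theta_j)\,,\label{good1}\\
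&\tau(\Omega_L)\leq\big(\nu(v)+\ep_0+\tfrac12w^{-q\beta}\big)L^D\,.\label{good2}
\end{align}
We work on this event and fix a minimizer $S$.

The pair $(I_{r_0},O_{r_0})$ is $\theta_0$-flat if $C_2$ is large. Indeed, let $\gamma$ be the straight path with $l=\lceil2h^d\rceil$ steps in a direction $\be_k$ such that $|v\cdot\be_k|\leq1/\sqrt2$. Then $\spa(\gamma)\geq l/2$ and $N(\gamma;I_{r_0},O_{r_0})\leq l\,|\partial_{L+2T}S|\leq ClL^D$.

Suppose that $(I_{r_j},O_{r_j})$ is $\theta_j$-flat for some $j<J$. Lemma \ref{entropy} provides a tube $(I,O)\in\cF(r_j,\theta_j)$ compatible with $S$, with $I_{r_{j+1}}\subset I$ and $O_{r_{j+1}}\subset O$. By compatibility, $F(I,O)\leq\tau(\Omega_L)$. Inequalities \eqref{good1} and \eqref{good2} then give
$$\overline F(I,O)\leq\big(\nu(v)+\ep_0+w^{-q\beta_{j+1}}\big)L^D\,.$$
If $j+1=J$, we are done. Otherwise $J\geq2$, so $\ep_0\leq w^{-q\beta}$, and Proposition \ref{flat} applies with $\ep=2w^{-q\beta_{j+1}}$. For $C_2\geq2(6/\kappa)^{1/q}$, it shows that $(I,O)$ is $\theta_{j+1}$-flat. By monotonicity, so is $(I_{r_{j+1}},O_{r_{j+1}})$, and the induction goes on.
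\end{proof}

\section{Maximal flow through a slab}\label{sslab}
Averaging the translates of a tube turns it into a slab with about the same volume, at no cost.

\begin{lem}\label{averaging}
Let $h,w\geq1$ and $\ep\geq0$. Suppose that, for arbitrarily large $L$, there is a tube in $\Lambda(L,h)$ with volume at most $wL^D$ and $\overline F(I,O)\leq(\nu(v)+\ep)L^D$. Then $\delta(w+4\sqrt d)\leq\ep$.
\end{lem}
\begin{proof}
Fix $m\geq1$, let $\Lambda=\Lambda(L,h+m+2)$, and take such a tube with $L$ much larger than $m$. Let $S$ be optimal for $F(I,O)$, chosen by a deterministic rule. For $y\in\sZ^d$, let $S_y$ be the set given by the translated rule for the tube $(I+y,O+y)$, with the same capacities. For $x$ within Euclidean distance $2$ of $\Lambda(m,m)$, we set
$$U(x)=L^{-D}\,\big|\{y\in\Lambda:\ x\notin S_y\}\big|\,.$$
The edges $\langle x-y,x-y+\be_k\rangle$, for $y\in\Lambda$ and $1\leq k\leq d$, are distinct and belong to $E(x+\cC_L)$. By stationarity,
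\begin{equation}\label{gradient}
\sum_{k=1}^d\E\Big[t(\langle x,x+\be_k\rangle)\,|U(x+\be_k)-U(x)|\Big]\leq\frac{\overline F(I,O)+O(L^{D-1})}{L^D}\leq\nu(v)+\ep+\frac1m\,.
\end{equation}

As $\Lambda=-\Lambda$, the number $L^DU(x)$ is within $wL^D$ of $|O\cap(x+\Lambda)|$. The set $O\Delta H^c$ is contained in $\Lambda(L,h)$, so all but $O(L^{D-1})$ of its points lie in $x+\Lambda$. Therefore
$$|O\cap(x+\Lambda)|=|H^c\cap(x+\Lambda)|+|O\cap H|-|H^c\setminus O|+O(L^{D-1})\,.$$
Moreover, $|H^c\cap(x+\Lambda)|$ is within $\sqrt d\,L^D+O(L^{D-1})$ of $(h+m+2+z(x))L^D$. After subtracting a deterministic constant from $U$, we thus have
\begin{equation}\label{close}
|U(x)-z(x)|\leq w+2\sqrt d\,.
\end{equation}

We now extract a level set. Below, $o(1)$ refers to $m\to\infty$. Let $\phi(s)$ be the expected capacity of the edges of $E(\Lambda(m,m))$ with exactly one endpoint in $\{U\leq s\}$. Summing \eqref{gradient}, we obtain $\int\phi(s)\,ds\leq(\nu(v)+\ep+o(1))\,2m^d$. Hence there is a deterministic $s$ with $|s|\leq m-\sqrt m$ and $\phi(s)\leq(\nu(v)+\ep+o(1))m^D$.

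Let $x_0\in\sZ^d$ be within Euclidean distance $\sqrt d$ of $sv$, and let $\Lambda'=\Lambda(m-2\sqrt d,w+4\sqrt d)$. By \eqref{close}, the sets $\{U\leq s\}$ and $x_0+H$ agree at the points where $|z(x)-z(x_0)|>w+3\sqrt d$. Consider the set equal to $\{U\leq s\}$ in $x_0+\Lambda'$ and to $x_0+H$ elsewhere. The gluing creates only lateral edges, at most $Cwm^{D-1}$ of them. Hence $\E\,\tau(\Lambda')\leq(\nu(v)+\ep+o(1))m^D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmslab}]
We apply Proposition \ref{iteration} with $h=w^4$, $\Omega_L=\Lambda(L,h)$ and $\ep_0=\delta(w^4)$. By Lemma \ref{regularity}, the tube it provides has volume at most $CwL^D$. By Lemma \ref{averaging}, there is a constant $C_3$ such that, for all large integers $w$,
\begin{equation}\label{recursion}
\delta(C_3w)\leq\delta(w^4)+w^{-q\beta}\qquad\text{if $\ 2q\beta<D\ $ or $\ \delta(w^4)\leq w^{-q\beta}$}\,.
\end{equation}
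We first use this with $q\beta=D/3$, along the sequence $w_0=w$, $w_{k+1}=\lfloor w_k^4/C_3\rfloor$. Since $\delta$ is non-increasing and tends to $0$, we get $\delta(C_3w)\leq\sum_kw_k^{-D/3}\leq Cw^{-D/3}$. It follows that $\delta(w^4)\leq w^{-D}$ for $w$ large.

Now let $\beta<D/(2q-1)$ be arbitrary. Then $q\beta<D$, so the second condition in \eqref{recursion} holds, and $\delta(C_3w)\leq2w^{-q\beta}$. The constants are absorbed by applying this to a slightly larger value of $\beta$.
\end{proof}

\section{Height of minimal cutsets}\label{sheight}
We prove a one-sided statement, which covers both the anchored cutsets and the cutsets around a convex set. We say that $S$ is a \emph{subminimizer above $H$} if $S\setminus H$ is finite and the capacity of $\partial S$ cannot be decreased by removing from $S$ a subset of $S\setminus H$. Let $\cU_n$ be the union of the sets $S\setminus H$, over all the subminimizers above $H$ such that $S\setminus H\subset\Lambda(n,n)$.

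\begin{prop}\label{oneside}
Let $0<\beta<D/(2q-1)$. For all $n\geq1$ and all $x$ with $z(x)>0$,
$$\Prb[x\in\cU_n]\leq Cn\,z(x)^{-1-\beta}\,.$$
\end{prop}
\begin{proof}
Let $w=\lfloor z(x)/C_4\rfloor$, where $C_4$ is a large constant chosen below. We may assume that $z(x)\leq n$, that $n$ is large and that $w\geq n^{1/(1+\beta)}$, since the bound is trivial otherwise. We open a periodic array of windows in the ceiling of a slab. Let
$$\cP=\{p\in10n\sZ^D:\ p+Q_{2n}\subset Q_L\}\,,$$
$$\Omega_L=\Lambda(L,w)\cup\{y\in\sZ^d:\ 0<z(y)\leq n,\ \pi y\in\cP+Q_{2n}\}\,.$$
This set is $(L,n)$-regular. Let $S^*$ be the largest minimizer in $\Omega_L$.

We first compare $\cU_n$ with $S^*$. Let $y\in\sZ^d$ satisfy $\pi y\in\cP+Q_n$ and $-z(x)/2\leq z(y)<-w$. Then $y+H\subset S^*$ and $y+\Lambda(n,n)\subset H\cup\Omega_L$. Let $S$ be a subminimizer above $y+H$ with $S\setminus(y+H)\subset y+\Lambda(n,n)$. The set $S\cup S^*$ agrees with $H$ outside $\Omega_L$, and it is a minimizer by \eqref{submod}. Hence $S\subset S^*$. By stationarity, $\Prb[x\in\cU_n]\leq\Prb[x+y\in S^*]$. There are at least $cz(x)L^D$ such points $y$, so
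\begin{equation}\label{compare}
cz(x)L^D\,\Prb[x\in\cU_n]\leq\E\,\big|S^*\cap\{z\geq z(x)/2\}\big|\,.
\end{equation}

We now bound the right-hand side. By Theorem \ref{thmslab}, Proposition \ref{iteration} applies with $h=n$ and $\ep_0=w^{-q\beta}$. Let $r=C_1w$, and let $I_r$, $O_r$ be associated with $S^*$. By Propositions \ref{iteration} and \ref{flat}, with probability going to $1$, the pair $(I_r,O_r)$ is $\theta$-flat with $\theta=Cw^{-\beta}$. Note that $\theta n\leq Cw$. We work on this event, and we let $\gamma$ be the corresponding path.

We cut $\gamma$ each time its projection has moved by at least $4n$, in the supremum norm of $\sR^D$, since the previous cut. This produces at least $c\spa(\gamma)/n$ complete segments. Shifting the range of summation $\cC_L$ by a point of $\gamma$ changes the count for a segment by $O(L^{D-1})$. By superadditivity, one of the segments has a displacement $\sigma$ such that $4n\leq\|\pi\sigma\|_\infty\leq4n+1$ and
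\begin{equation}\label{pairs}
\big|\{y\in\cC_L:\ (y,y+\sigma)\in(I_r\times O_r)\cup(O_r\times I_r)\}\big|\leq C\theta nL^D\,.
\end{equation}
Say that $y$ is \emph{far} if $\pi y$ is at distance at least $3n$ from $10n\sZ^D$ in the supremum norm. Let $w'=w+\sqrt d\,r$, which is at most $n$ if $C_4$ is large. Every point of height less than $-w'$ belongs to $I_r$, and every far point of height more than $w'$ belongs to $O_r$.

Consequently, every far point $y\in\cC_L$ with $w'<z(y)<-z(\sigma)-w'$ is counted in \eqref{pairs}. The far points have positive density and $\theta n\leq Cw$. This forces $z(\sigma)\geq-C_5w$, for a constant $C_5$ that does not depend on $C_4$.

Let $Y$ be the set of points of $I_r$ of height more than $w'+C_5w$. If $y\in Y$, then $y\in S^*$ and $z(y)>w$, so $\pi y\in\cP+Q_{2n}$. Hence $y+\sigma$ is far and has height more than $w'$. Thus $y$ is counted in \eqref{pairs}, and $|Y|\leq C\theta nL^D$.

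Finally, let $y'\in S^*$ have height at least $z(x)/2$. If $C_4$ is large, then $Kr\leq n$, and by Lemma \ref{regularity} the cube $B(y',(K+1)r)$ contains at least $r^d$ points of $I_r$. For $C_4$ large, these points all belong to $Y$. By double counting, the number of such $y'$ is at most $C|Y|\leq C\theta nL^D$.

Outside our event, $|S^*\setminus H|\leq CnL^D$. Letting $L$ go to infinity in \eqref{compare}, we obtain $\Prb[x\in\cU_n]\leq C\theta n/z(x)$, which is the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmheight}]
A minimizer $S$ in $\Omega$ is a subminimizer above $H$. Let $y\in S$ with $r:=z(y)/(2\sqrt d)\geq1$. The cube $B(y,r)$ is disjoint from $H$, so Lemma \ref{density} gives $cr^d\leq|\Omega\cap B(y,r)|\leq Crn^D$. Hence $z(y)\leq Cn$, and $S\setminus H\subset\cU_{Cn}$. Proposition \ref{oneside} gives the bound when $z(x)>0$. When $z(x)<0$, we apply the same argument to $S^c$ and to $-v$, which is also $(q,\kappa)$-curved. For the last claim, note that for $m\geq1$,
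\begin{equation}\label{sum}
\sum_{x\in\cC_m}\min\big(1,\,Cn|z(x)|^{-1-\beta}\big)\leq Cm^Dn^{1/(1+\beta)}\,,
\end{equation}
and take $m=2n$.
\end{proof}

\section{Bounds on the variance}\label{svar}
In this section we prove Theorem \ref{thmvar}. The constants may now depend on $G$, $A$, $P$ and $\eta$. As $G(\{a\})<1-p_c(d)$, we can fix $a'>a$ such that $G([a,a'])<1-p_c(d)$. An edge $e$ is called \emph{heavy} if $t(e)>a'$. Given a random set $S$, we write $p(e)=\Prb[e\in\partial S,\ e\text{ is heavy}]$.

\begin{lem}\label{heavy}
There is $c_1>0$ such that the following holds for every unit vector $v$ and every random set $S$. Let $2\leq W\leq c_1m$ and $\Lambda=\Lambda(m,3W)$. If $\E|(S\Delta H)\cap\Lambda|\leq c_1Wm^D$, then
$$\sum_{e\subset\Lambda}p(e)^2\geq c\,\frac{m^D}W\,.$$
\end{lem}
\begin{proof}
By Theorem \ref{LLN}, the flow constant of the capacities $\mathbf 1\{e\text{ is heavy}\}$ is a norm. Its Wulff crystal thus contains a ball of radius $c_0>0$ centered at $0$. Proposition \ref{streams} gives a stationary stream $f$ for these capacities with mean $c_0v$. It is bounded by $1$ and supported on the heavy edges.

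For $s\in[W,2W]$, let $S_s$ be equal to $(S\cup H_{-s})\cap H_s$ in $\Lambda$ and to $H$ elsewhere. At most $CWm^{D-1}$ edges of $\partial_mS_s$ are not included in $\Lambda$. Each of the others belongs to $\partial S$, or has an endpoint $x\in(S\Delta H)\cap\Lambda$ with $\big||z(x)|-s\big|\leq1$. Since $\flux_m(f,H)=\flux_m(f,S_s)$, averaging over $s$ gives
$$\flux_m(f,H)\leq\big|\{e\subset\Lambda:\ e\in\partial S,\ e\text{ is heavy}\}\big|+\frac{4d}W\,|(S\Delta H)\cap\Lambda|+CWm^{D-1}\,.$$
We take expectations and use \eqref{flux}. For $c_1$ small, we get $\sum_{e\subset\Lambda}p(e)\geq c_0m^D/2$. As $\Lambda$ contains at most $CWm^D$ edges, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmvar}]
In case (i), comparison with $nA\cap\sZ^d$ allows us to restrict the infimum to the sets $S$ with $|\partial S|\leq Cn^D$ whose components all meet $nA$. These sets satisfy $|S|\leq Cn^d$ and form a finite family. In case (ii), comparison with $H$ gives the same bound on the number of edges. The upper bound on the variance then follows from \eqref{conc}.

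Let $S$ be an optimal set, chosen by a deterministic rule, and let $a''=(a+a')/2$. In case (ii), we only consider the edges of $E(\cyl(nP,h_n))$. Let $\psi_e(r)$ be the expectation of $X_n$ when $t(e)$ is set to $r$, and let $t'$ be an independent variable with law $G$. The flow $X_n$ is non-decreasing in $t(e)$. If $e$ is a heavy edge of $\partial S$, lowering its capacity to a value at most $a''$ decreases $X_n$ by at least $a'-a''$. Hence
$$\E\Big[\big(\psi_e(t(e))-\psi_e(t')\big)\mathbf 1\{t(e)>a',\ t'\leq a''\}\Big]\geq(a'-a'')\,G([a,a''])\,p(e)\,.$$
Here $G([a,a''])>0$, because $a$ belongs to the support of $G$. By the Cauchy--Schwarz inequality, $\Var\psi_e(t(e))\geq c\,p(e)^2$. The variables $\psi_e(t(e))-\E X_n$ are the projections of $X_n$ on mutually orthogonal subspaces, so
\begin{equation}\label{chaos}
\Var(X_n)\geq c\sum_ep(e)^2\,.
\end{equation}
We may assume that $\frac3{d+2}+\eta<1$. Let $W=n^{\frac3{d+2}+\frac\eta2}$. We take $q=2$ and $\beta<D/3$ so close to $D/3$ that $n^{1/(1+\beta)}=o(W)$. It suffices to show that $\sum_ep(e)^2\geq cn^D/W$.

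Consider case (ii). Let $x_0$ be a lattice point nearest to the center of $nP$, and let $m=cn$ be small enough that $x_0+\cC_m$ projects into $nP$. Every edge of $\partial S$ included in $x_0+\cC_m$ has an endpoint in $\cyl(nP,h_n)$. In $x_0+\cC_m$, the sets $H$ and $x_0+H$ differ in at most $Cm^D$ points. By Theorem \ref{thmheight}, Lemma \ref{heavy} applies in $x_0+\Lambda(m,3W)$, and this gives the result.

Consider case (i). By Lemma \ref{density} and the bound $|S|\leq Cn^d$, the set $S$ lies within distance $Cn$ of $nA$. By the hypothesis on $A$ and \cite{McMullen}, there are $\kappa,\rho>0$ and a set $\Gamma\subset\partial A$ with $\cH^{D}(\Gamma)>0$ that has the following property. Each $y\in\Gamma$ belongs to a ball of radius $\rho$ contained in $A$, and $n_A(y)$ is $(2,\kappa)$-curved. Let $m=c_2\sqrt{nW}$, where $c_2$ is a small constant. Note that $W=o(m)$ and $m=o(n)$.

Fix $y\in\Gamma$ and take $v=n_A(y)$. Let $x_0$ be a lattice point within Euclidean distance $2\sqrt d$ of $ny$ such that $z(x_0)\geq z(ny)$. We set $\Lambda_y=x_0+\Lambda(m,3W)$. As $nA\cap\sZ^d\subset x_0+H$, the set $S$ is a subminimizer above $x_0+H$. Proposition \ref{oneside} and \eqref{sum} give, uniformly in $y\in\Gamma$,
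$$\E\big|\Lambda_y\cap S\setminus(x_0+H)\big|\leq Cm^Dn^{1/(1+\beta)}=o(Wm^D)\,.$$
On the other side, $S$ contains the lattice points of a ball of radius $\rho n$ tangent to $\partial(nA)$ at $ny$. The points of $\Lambda_y\cap(x_0+H)\setminus S$ are therefore at depth at most $C(1+m^2/n)$ below $x_0$, and there are at most $C(1+c_2^2W)m^D$ of them. For $c_2$ small and $n$ large, Lemma \ref{heavy} applies in $\Lambda_y$.

It remains to add up these contributions. Take a maximal subset of $\Gamma$ whose points are at mutual distances at least $Cm/n$, with $C$ so large that the corresponding cylinders $\Lambda_y$ are disjoint. The balls of radius $Cm/n$ around these points cover $\Gamma$. Since $\cH^D(\Gamma)>0$, there are at least $c(n/m)^D$ of them. Hence
$$\sum_ep(e)^2\geq c\Big(\frac nm\Big)^D\,\frac{m^D}W=c\,\frac{n^D}W\,,$$
and \eqref{chaos} completes the proof.
\end{proof}

\end{document}
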